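\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}
\usepackage[onehalfspacing]{setspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{Dehn functions of fundamental groups of graphs of abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65; Secondary 20E06, 20F10}
\keywords{Dehn functions, graphs of abelian groups, subgroup distortion, coherent groups, counter machines}

\begin{abstract}
We realize $e^{g(n)}$ as the Dehn function of a finite graph of finitely generated abelian groups, for every efficiently computable function $g$ whose growth exponents are bounded away from $0$ and $1$. In particular, for each rational $0<\alpha<1$ there is a coherent group with Dehn function $e^{n^\alpha}$.
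\end{abstract}

\maketitle

\section{Introduction}

Write $\mathfrak{A}$ for the class of fundamental groups of finite graphs of finitely generated abelian groups. These groups are coherent, by work of Karrass and Solitar \cite{KS70,KS71}, and Gandini, Meinert and R\"uping \cite{GMR15} proved that they satisfy the Farrell-Jones Conjecture by comparing them with CAT(0)-groups and with groups of the form $\Q^m\rtimes F_n$. Their geometry is less well understood. Bridson and Gersten \cite{BG96} showed that the Dehn function of $\Z^m\rtimes\Z$ is polynomial or exponential. Brady and Bridson \cite{BB00} found groups in $\mathfrak{A}$ with Dehn function $n^\beta$ for a dense set of $\beta\geq2$, and Brady, Bridson, Forester and Shankar \cite{BBFS09} obtained all rational $\beta\geq 2$; see also \cite{MP24}. As far as we know, every Dehn function that has been computed in $\mathfrak{A}$ is polynomially bounded or exponential. Among all finitely presented groups, by contrast, Sapir, Birget and Rips \cite{SBR02} realized essentially every efficiently computable function above $n^4$.

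We show that a large part of this flexibility is already present in $\mathfrak{A}$. Given a machine that acts on configurations $c\in\Z^d$ by partial affine maps, we encode $c$ by an arbitrary multiple $h\cdot(1,c)$ in a free abelian vertex group. Stable letters carry out the moves of the machine, and some of them double the scale $h$. The edge groups force the configuration to be spelled out in unary between any two moves. A word may try to cheat by adding vectors along the way, but we show that the cheap vectors are too small to have any effect once $h$ is large (Proposition~\ref{prop: upper bound}). The distortion of the vertex group therefore records how often the machine can double $h$ at a given cost. Since this rate can be prescribed (Proposition~\ref{prop: realization}), we arrive at the following result.

\begin{maintheorem}
Let $g\colon[1,\infty)\to[1,\infty)$ be an increasing function, and suppose that there are $\varepsilon>0$ and $C\geq1$ with the following properties.
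\begin{enumerate}
\item\label{cond: growth} For all $\lambda,n\geq1$ we have $C^{-1}\lambda^{\varepsilon}\leq g(\lambda n)/g(n)\leq C\lambda^{1-\varepsilon}$.
\item\label{cond: computable} Some Turing machine, given $k$ in binary, computes in space $o(k)$ an integer $\ell(k)$ with $|\ell(k)-\log_2g(2^k)|\leq C$.
\end{enumerate}
Then there is a group in $\mathfrak{A}$ whose Dehn function is equivalent to $e^{g(n)}$.
\end{maintheorem}

The graph can be taken to have a single vertex, and all vertex and edge groups to be free abelian.

Recall that a group is \emph{coherent} if its finitely generated subgroups are finitely presented.

\begin{corollary}\label{cor: stretched}
Let $0<\alpha<1$ be a number whose first $m$ binary digits can be computed in space $o(2^m)$, for instance an algebraic number. Then there is a coherent group with Dehn function $e^{n^\alpha}$. There is also a coherent group whose Dehn function $\delta$ is such that $\log\log\delta(n)/\log n$ does not converge.
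\end{corollary}

\begin{remark}
Our result concerns the geometry of the groups in $\mathfrak{A}$ and gives no new case of the Farrell-Jones Conjecture. It also stops short of describing all Dehn functions in $\mathfrak{A}$: we do not determine which functions occur below every $e^{n^\varepsilon}$, or above every $e^{n^{1-\varepsilon}}$.
\end{remark}

\section{Facts about Dehn functions}

The \emph{Dehn function} $\delta(n)$ of a finite presentation is the largest number of relators needed to trivialize a null-homotopic word of length at most $n$. We write $f\preceq f'$ if there is a constant $K$ with $f(n)\leq Kf'(Kn+K)+Kn+K$ for all $n$, and call $f$ and $f'$ \emph{equivalent} if $f\preceq f'\preceq f$. Up to equivalence, $\delta$ depends only on the group. The first two statements below are standard, and we include the proofs for convenience. Much more general upper bounds can be found in \cite{LW26}.

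Let $V=\Z^m$, written additively and equipped with the $\ell^1$-norm. Consider finitely many isomorphisms $\varphi_z\colon A_z\to B_z$ between subgroups of $V$, and let
\begin{equation}\label{eq: hnn}
G=\langle\, V,\ (z)\mid zaz^{-1}=\varphi_z(a)\text{ for }a\in A_z\,\rangle\in\mathfrak{A}.
\end{equation}
We call both $z$ and $z^{-1}$ \emph{stable letters}, and put $A_{z^{-1}}=B_z$ and $\varphi_{z^{-1}}=\varphi_z^{-1}$. The standard basis vectors of $V$ and their inverses are the \emph{vertex letters}. The \emph{distortion} $\Delta(n)$ is the largest norm of an element of $V$ that is represented by a word of length at most $n$. It is nondecreasing, and $\Delta(1)=1$.

\begin{lemma}\label{lem: pieces}
A word that represents an element of $V$ is a concatenation of pieces, each of which is a vertex letter or has the form $zW'z^{-1}$, where $z$ is a stable letter and $W'$ represents an element of $A_z$.
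\end{lemma}

\begin{proof}
The word traces a closed edge path in the Bass-Serre tree, based at the vertex $o$ with stabilizer $V$. Cut the word after every prefix that fixes $o$. A piece other than a vertex letter traces a path that meets $o$ only at its ends, so it returns to $o$ along the edge by which it left. Such a piece has the form $zW'z^{-1}$ with $W'$ representing an element $a\in V$. As $zaz^{-1}\in V$, Britton's lemma gives $a\in A_z$.
\end{proof}

\begin{proposition}\label{prop: dehn and distortion}
We have $\delta(n)=O(n\Delta(n)^2)$. If some stable letter $r$ has $\varphi_r=\mathrm{id}_V$, then also $\Delta\preceq\delta$.
\end{proposition}

\begin{proof}
As relators we take the commutators of the basis vectors of $V$, together with the relations in \eqref{eq: hnn} for $a$ in a basis of $A_z$. For $v\in V$ fix a word $\hat v$ of length $\|v\|$ in the vertex letters that represents $v$. Converting $\hat v\hat w$ into $\widehat{v+w}$ takes $O((\|v\|+\|w\|)^2)$ relators. An element $a\in A_z$ is a sum of $O(\|a\|)$ basis elements of $A_z$ and their negatives, so converting $z\hat az^{-1}$ into $\widehat{\varphi_z(a)}$ takes $O(\|a\|^2)$ relators. By Lemma~\ref{lem: pieces} and induction, a null-homotopic word of length at most $n$ is trivialized by at most $2n$ such conversions. Each vector that occurs is represented by a subword, and so has norm at most $\Delta(n)$. This proves the upper bound.

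For the lower bound, use the standard basis for $A_r=V$. Let $W$ be a word of length at most $n$ that represents a vector $v$ of norm $\Delta(n)$. Sending $r$ to $1$ and fixing the other generators defines an endomorphism of $G$, so we may assume that $W$ does not involve $r$. In a van Kampen diagram for $rWr^{-1}W^{-1}$, the two boundary edges labelled $r$ are joined by an $r$-corridor. A side of this corridor is labelled by a word in the vertex letters that represents $v$. Hence the corridor has at least $\|v\|$ cells, and $\delta(2n+2)\geq\Delta(n)$.
\end{proof}

To bound $\Delta$ we will follow the longest piece of a word and regard all other pieces as errors.

\begin{corollary}\label{cor: pseudo-orbit}
Let $v\in V$ be represented by a word of length at most $n$, where $n\geq2$. Then there are $N\leq n$, stable letters $z_1,\ldots,z_N$ and vectors $v_0,\ldots,v_N=v$ and $\eta_1,\ldots,\eta_N$ in $V$ such that
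\[
v_{j-1}\in A_{z_j},\qquad v_j=\varphi_{z_j}(v_{j-1})+\eta_j,\qquad \|v_0\|+\sum_{j=1}^N\|\eta_j\|\leq n\,\Delta(\lfloor n/2\rfloor).
\]
\end{corollary}

\begin{proof}
Decompose the word as in Lemma~\ref{lem: pieces}. At most one piece is longer than $n/2$, and such a piece has the form $zW'z^{-1}$. If there is one, set the other pieces aside and repeat the procedure with $W'$, keeping the same $n$. If there is none, set all pieces aside and stop. The sums of the pieces set aside at the successive stages are $\eta_N,\ldots,\eta_1,v_0$. These pieces are disjoint subwords of length at most $n/2$, so there are at most $n$ of them and each represents a vector of norm at most $\Delta(\lfloor n/2\rfloor)$.
\end{proof}

\section{Affine machines}

The machines in this section are variants of the counter machines of Minsky \cite{Mi67} and of the piecewise affine iterations of Conway \cite{Co72}. Minsky machines were used to control Dehn functions of solvable groups in \cite{KMS17}.

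An \emph{affine machine} of dimension $d$ is a finite set $R$ of \emph{rules}. A rule $\rho$ consists of a nonempty affine subspace $X_\rho\subseteq\Q^d$, an injective affine map $f_\rho\colon X_\rho\to\Q^d$ and a \emph{mark} $w(\rho)\in\{0,1\}$. The elements of $\Z^d$ are called \emph{configurations}. The rule $\rho$ \emph{applies} to a configuration $c$ if $c\in X_\rho$ and $f_\rho(c)\in\Z^d$, and the passage from $c$ to $f_\rho(c)$ is then a \emph{move} with mark $w(\rho)$. All our machines are \emph{deterministic}: at most one rule applies to each configuration.

A \emph{run} is a sequence of configurations $c_0,\ldots,c_k$, each obtained from the previous one by a move. Its \emph{cost} is $\sum_{i=0}^k(1+\|c_i\|)$ and its \emph{score} is the sum of the marks of its moves. Let $\gamma(n)$ be the largest score of a run of cost at most $n$. We stress that a run may start at any configuration.

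\begin{example}\label{ex: successor}
Let $d=1$, and let the only rule be $c\mapsto c+1$, defined on all of $\Q$ and with mark $1$. A run of score $k$ consists of $k+1$ consecutive integers. The least possible cost of such a run is comparable to $k^2$, so $\gamma(n)$ is comparable to $\sqrt n$ for large $n$.
\end{example}

In a group every move can be undone. A \emph{walk} is a sequence of configurations in which each step is a move, a move taken backwards, or a repetition of the same configuration. Its cost is defined as for runs. Its score is the sum of the marks of the forward moves minus the sum of the marks of the backward moves. The following argument goes back to Post \cite{Po47}.

\begin{lemma}\label{lem: walks}
A walk of cost at most $n$ has score at most $\gamma(n)$.
\end{lemma}

\begin{proof}
Delete all repetitions. If a backward move is followed by a forward move, then both use a rule that applies to the configuration between them. By determinism they are inverse to each other, and we delete them as well. These deletions preserve the score and do not increase the cost. What finally remains is a run followed by backward moves, and its score is at most the score of that run.
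\end{proof}

\begin{proposition}\label{prop: realization}
Let $g$ be as in the Main Theorem. Then there are an affine machine and a constant $K$ such that $g(n)\leq K\gamma(Kn)$ and $\gamma(n)\leq Kg(n)$ for all $n\geq1$.
\end{proposition}

We will describe the machine as a program for a finite control with finitely many stacks over the alphabet $\{1,2\}$. Such a program is turned into an affine machine as follows. One coordinate of $\Z^d$ holds the number of the control state, and each of the others holds a stack. The stack $a_1\ldots a_m$ of \emph{height} $m$, with $a_1$ on top, is stored as $x=\sum_ia_i4^{i-1}$, so that $1+x$ is comparable to $4^m$. Each rule requires the state coordinate to have one given value and replaces it by another. There are three kinds of states:
\begin{itemize}
\item A \emph{writing} state has one rule, which acts on a given stack by $x\mapsto4x+a$ with $a\in\{1,2\}$.
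\item A \emph{reading} state has three rules for a given stack, which may lead to different states. Two of them act by $x\mapsto(x-a)/4$ for $a=1,2$. The third requires $x=0$ and leaves the stack unchanged.
\item A \emph{stopping} state has no rule.
\end{itemize}
The rules of a reading state apply when $x\equiv1\pmod 4$, when $x\equiv2\pmod4$ and when $x=0$, respectively, so the machine is deterministic. If a coordinate can be read repeatedly until the third rule applies, then it was the code of a stack. Finally, two stacks simulate a Turing tape, with heights at most a constant multiple of the space used.

\begin{proof}[Proof of Proposition~\ref{prop: realization}]
Fix an integer $a\geq3/\varepsilon$. Implied constants may depend on $g$ and $a$, and $\asymp$ denotes equality up to such constants. For $j\geq1$ let $k_j$ be the least $k\geq0$ with $\ell(k)\geq aj$, and put $T_j=2^{k_j-aj}$. By (\ref{cond: growth}) and (\ref{cond: computable}), the function $\ell$ has bounded increments and satisfies $\varepsilon k-O(1)\leq\ell(k)\leq(1-\varepsilon)k+O(1)$. It follows that $k_j=O(j)$ and that $k_j-aj\geq\varepsilon k_j-O(1)\geq\varepsilon aj-O(1)$, and hence
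\begin{equation}\label{eq: Tj}
g(2^{k_j})\asymp2^{aj},\qquad T_j\asymp\frac{2^{k_j}}{g(2^{k_j})},\qquad 8^j=O(T_j).
\end{equation}
Choose an integer $b\geq1$ with $k_j\leq2bj$ for all $j$, and let $p_j=\max\{0,\lfloor(k_j-aj)/2b\rfloor\}$. Then $p_j\leq j$ and $4^{bp_j}\asymp T_j$.

The machine has $a$ \emph{counter stacks} and some auxiliary stacks. Starting from a distinguished state $q$, it performs the following \emph{round}.
\begin{itemize}
\item[(i)] Check that all auxiliary stacks are empty. Transfer the counter stacks to auxiliary stacks and back, and check in doing so that they all have the same height $j\geq1$. Stop if a check fails.
\item[(ii)] Compute $p_j$ and write it in unary on an auxiliary stack. Empty the other auxiliary stacks.
\item[(iii)] Empty that stack, and for each symbol removed from it write $b$ symbols on a second auxiliary stack. Then empty the second stack.
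\item[(iv)] Regard the counter stacks together as a binary number with $aj$ digits, and add one. In case of overflow, replace them by the number zero with $a(j+1)$ digits. Empty the auxiliary stacks and return to $q$.
\end{itemize}
The state $q$ is entered only at the end of (iv). The rules leading to $q$ have mark $1$, and all other rules have mark $0$.

Consider a completed round, starting at an arbitrary configuration with state $q$. Since (i) was passed, all stack coordinates were codes of stacks, and the round has a well-defined height $j$. The number $k_j$ is found by computing $\ell(0),\ell(1),\ldots$ in turn. This needs space $o(j)$ and therefore $2^{o(j)}$ steps. The remaining work in (i), (ii) and (iv) takes polynomially many steps in $j$. Throughout these three parts all stacks have height at most $j+O(1)$, so they cost $2^{o(j)}4^j=O(T_j)$. In (iii) the second stack contributes two geometric series with largest term comparable to $4^{bp_j}$, and the other coordinates contribute $O(j4^j)$. Thus a round of height $j$ has cost $\asymp T_j$.

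For the lower bound on $\gamma$ we may assume that $n\geq2^{k_1}$. Let $j$ be maximal with $2^{k_j}\leq n$, so that $g(n)\leq g(2^{k_{j+1}})=O(2^{aj})$. If the counter starts at zero with $aj$ digits, the machine performs $2^{aj}$ rounds of height $j$. This is a run of score $2^{aj}$ and of cost $O(2^{aj}T_j)=O(n)$.

For the upper bound, consider any run of cost at most $n$. Its score exceeds the number of its completed rounds by at most one. These rounds start with pairwise different contents of the counter stacks, so at most $2^{aj}$ of them have height $j$. If $2^{k_j}\leq n$, then $2^{aj}=O(g(n))$ by \eqref{eq: Tj}. Summing a geometric series, we see that there are $O(g(n))$ rounds of such heights. If $2^{k_j}>n$, then (\ref{cond: growth}) gives $2^{k_j}/g(2^{k_j})\geq n/(Cg(n))$. By \eqref{eq: Tj}, each round of such a height costs at least a fixed positive multiple of $n/g(n)$, so there are $O(g(n))$ of these as well.
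\end{proof}

\section{Proof of the main theorem}

We first associate a group to an affine machine $R$ of dimension $d$. For $\rho\in R$ let $\widehat X_\rho\subseteq\Q\times\Q^d$ be the linear span of $\{1\}\times X_\rho$. There is a unique linear map $L_\rho\colon\widehat X_\rho\to\Q\times\Q^d$ with
\[
L_\rho(1,c)=2^{w(\rho)}\,(1,f_\rho(c))\qquad\text{for }c\in X_\rho.
\]
It is injective and multiplies the first coordinate by $2^{w(\rho)}$.

Let $E=R\times\{-,+\}$, and put
\[
U=\Z\times\Z^d,\qquad V=U\times(\Z^d)^E.
\]
We write the elements of $V$ as $(h,x,(y_e)_{e\in E})$ and call $(h,x)$ the \emph{$U$-part}. For $e\in E$ let $\iota_e\colon U\to V$ send $(h,x)$ to the vector with $U$-part $(h,x)$, with $y_e=x$, and with $y_{e'}=0$ for $e'\neq e$. Define $G_R$ as in \eqref{eq: hnn}, with the following stable letters and their inverses:
\begin{itemize}
\item for $\rho\in R$ a letter $t_\rho$, which conjugates $\iota_{(\rho,-)}(u)$ to $\iota_{(\rho,+)}(L_\rho u)$ for all $u\in U\cap\widehat X_\rho$ with $L_\rho u\in U$;
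\item for $e\in E$ and $1\leq l\leq d$ a letter $s_{e,l}$, which acts on all of $V$ by adding $h$ to the $l$-th coordinate of $y_e$;
\item a letter $r$, which commutes with $V$.
\end{itemize}
Let $\Delta$ be the distortion of $V$ in $G_R$.

\begin{lemma}\label{lem: lower bound}
For all $n\geq1$ we have $\Delta(5n)\geq2^{\gamma(n)}$.
\end{lemma}

\begin{proof}
Suppose that $\rho$ moves $c$ to $c'$, and let $h\in\Z$. A word of length $\|c\|$ in the letters $s_{(\rho,-),l}^{\pm1}$ conjugates $(h,hc,0)$ to $\iota_{(\rho,-)}(h,hc)$. The letter $t_\rho$ conjugates this to $\iota_{(\rho,+)}(h',h'c')$, where $h'=2^{w(\rho)}h$. A word of length $\|c'\|$ in the letters $s_{(\rho,+),l}^{\pm1}$ conjugates the result to $(h',h'c',0)$.

Now take a run $c_0,\ldots,c_k$ of cost at most $n$ and of score $\gamma(n)$. By the above, a word of length at most $2n$ conjugates $(1,c_0,0)$ to $2^{\gamma(n)}(1,c_k,0)$. Since $\|(1,c_0,0)\|\leq n$, the claim follows.
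\end{proof}

\begin{proposition}\label{prop: upper bound}
There is a constant $K$ such that $\Delta(n)\leq Kn^4\,2^{\gamma(n)}\,\Delta(\lfloor n/2\rfloor)$ for all $n\geq2$.
\end{proposition}

\begin{proof}
Let $v\in V$ be represented by a word of length at most $n$, and take $z_j$, $v_j$ and $\eta_j$ as in Corollary~\ref{cor: pseudo-orbit}. Put $D=n\Delta(\lfloor n/2\rfloor)$. We have to show that $\|v\|=O(n^3D\,2^{\gamma(n)})$. Here and below, implied constants depend only on the machine. We think of $v$ as produced from $v_0$ in $N$ steps, where step $j$ applies $\varphi_{z_j}$ and is followed by the addition of the \emph{error} $\eta_j$.

Call $j$ a \emph{rule step} if $z_j=t_\rho^{\pm1}$ for some $\rho$. The other steps do not change the $U$-part. Say that $t_\rho$ has \emph{entrance} $(\rho,-)$ and \emph{exit} $(\rho,+)$, and the other way round for $t_\rho^{-1}$. A rule step with entrance $e$ and exit $e'$ takes a vector in $\iota_e(U)$ to a vector in $\iota_{e'}(U)$. The exit of one rule step equals the entrance of the next rule step exactly when their letters are inverse to each other. Divide the sequence of rule steps into maximal \emph{blocks} $B_1,\ldots,B_k$ within which each letter is inverse to the one before.

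Let $u_i^-$ be the $U$-part immediately before the first step of $B_i$, and let $u_i^+=(h_i,x_i)$ be the $U$-part immediately after its last step. Then
\begin{equation}\label{eq: between blocks}
u_1^-=O(D),\qquad u_{i+1}^-=u_i^++O(D).
\end{equation}
Let $M_i$ be the identity if $B_i$ has an even number of steps. Otherwise let $M_i=L_\rho^{\pm1}$, where $t_\rho^{\pm1}$ is the first letter of $B_i$. In either case $u_i^-$ lies in the domain of $M_i$, and $M_i$ multiplies the first coordinate by some $\mu_i\in\{\frac12,1,2\}$. We claim that
\begin{equation}\label{eq: across blocks}
u_i^+=M_iu_i^-+O(D).
\end{equation}
To see this, group the steps of $B_i$ into consecutive pairs, with one step left over if their number is odd. If the first step of a pair acts on the $U$-part by $L$, then the pair takes $u$ to $L^{-1}(Lu+\eta)$, where $\eta$ is the $U$-part of the sum of the errors between the two steps. Both $Lu$ and $Lu+\eta$ lie in the image of $L$, so the result is $u+L^{-1}\eta=u+O(\|\eta\|)$. Each error is counted only once, so all the pairs, and the errors between them, change the $U$-part by $O(D)$ in total. Applying the remaining step, if there is one, proves \eqref{eq: across blocks}. From \eqref{eq: between blocks} and \eqref{eq: across blocks} we obtain
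\begin{equation}\label{eq: scale}
h_1=O(D),\qquad h_{i+1}=\mu_{i+1}h_i+O(D).
\end{equation}

Next we read off a configuration between any two blocks. Let $i<k$, and let $e$ be the exit of the last step of $B_i$. Immediately after that step we have $y_e=x_i$. The first step of $B_{i+1}$ has an entrance different from $e$, so immediately before it we have $y_e=0$. In between, $y_e$ is changed only by errors and by letters $s_{e,l}^{\pm1}$. Each of these letters adds $\pm h$ to a coordinate of $y_e$, where the current value of $h$ satisfies $|h-h_i|\leq D$. Hence there is a configuration $c_i\in\Z^d$, with $\|c_i\|$ at most the number of steps between $B_i$ and $B_{i+1}$, such that
\begin{equation}\label{eq: measurement}
u_i^+=h_i\cdot(1,c_i)+O(nD).
\end{equation}
Every block contains at least one step, and so
\begin{equation}\label{eq: cost}
\sum_{i=1}^{k-1}(1+\|c_i\|)\leq N\leq n.
\end{equation}

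We now show that these configurations obey the machine as long as the scale is large. Only finitely many maps $M$ can occur as $M_i$. For each of them, fix an extension $\widetilde M$ to a linear endomorphism of $\Q^{1+d}$, and a linear endomorphism $P_M$ whose kernel is the domain of $M$. Let $i\leq k-2$, and write $M=M_{i+1}$ and $\mu=\mu_{i+1}$. By \eqref{eq: between blocks} and \eqref{eq: measurement}, the vector $u_{i+1}^-\in\ker P_M$ equals $h_i(1,c_i)+O(nD)$. By \eqref{eq: scale}, \eqref{eq: measurement} and \eqref{eq: cost} we have $u_{i+1}^+=\mu h_i(1,c_{i+1})+O(nD)$. Together with \eqref{eq: across blocks} this gives
\[
h_i\cdot P_M(1,c_i)=O(nD),\qquad h_i\cdot\bigl(\widetilde M(1,c_i)-\mu(1,c_{i+1})\bigr)=O(nD).
\]
The two vectors that are multiplied by $h_i$ have rational entries whose denominators are bounded in terms of the machine. Consequently, there is a constant $K_0$ such that both vanish whenever $|h_i|\geq K_0nD$. In that case $(1,c_i)$ lies in the domain of $M$ and $M(1,c_i)=\mu(1,c_{i+1})$. This says that the passage from $c_i$ to $c_{i+1}$ is a repetition, a move or a backward move, with score $\log_2\mu$. After enlarging $K_0$, we may also assume by \eqref{eq: scale} that
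\begin{equation}\label{eq: growth of scale}
|h_{i+1}|\leq\mu_{i+1}\Bigl(1+\frac1n\Bigr)|h_i|\qquad\text{whenever }|h_i|\geq K_0nD.
\end{equation}

Suppose that $k\geq2$. We claim that $h_{k-1}=O(nD\,2^{\gamma(n)})$. This is clear if $|h_{k-1}|<K_0nD$. Otherwise, let $i_0$ be minimal such that $|h_i|\geq K_0nD$ for all $i_0\leq i\leq k-1$. Then $h_{i_0}=O(nD)$ by \eqref{eq: scale}. The configurations $c_{i_0},\ldots,c_{k-1}$ form a walk, whose cost is at most $n$ by \eqref{eq: cost}. Lemma~\ref{lem: walks} shows that $\mu_{i_0+1}\cdots\mu_{k-1}\leq2^{\gamma(n)}$, and \eqref{eq: growth of scale} yields
\[
|h_{k-1}|\leq2^{\gamma(n)}\Bigl(1+\frac1n\Bigr)^n|h_{i_0}|=O(nD\,2^{\gamma(n)}),
\]
as claimed.

It follows from \eqref{eq: measurement} and \eqref{eq: cost} that $u_{k-1}^+=O(n^2D\,2^{\gamma(n)})$. By \eqref{eq: between blocks} and \eqref{eq: across blocks} the same bound holds for $u_k^+$, and this is true for $k=1$ as well. Immediately after the last rule step the whole vector is $\iota_e(u_k^+)$ for some $e$, so its norm is $O(n^2D\,2^{\gamma(n)})$. If there is no rule step we start instead from $v_0$, whose norm is at most $D$. From this point on, $h$ changes by at most $D$, the errors have total norm at most $D$, and each of the at most $n$ remaining steps changes the norm by at most $|h|$. Therefore $\|v\|=O(n^3D\,2^{\gamma(n)})$.
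\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $R$ be the machine provided by Proposition~\ref{prop: realization}, and let $\delta$ be the Dehn function of $G_R\in\mathfrak{A}$. Iterating Proposition~\ref{prop: upper bound} gives, for $n\geq2$,
\[
\log_2\Delta(n)\leq\sum_{2^i\leq n}\gamma(\lfloor n/2^i\rfloor)+O(\log^2n).
\]
By Proposition~\ref{prop: realization} and condition (\ref{cond: growth}), the $i$-th summand is $O(2^{-\varepsilon i}g(n))$, and $\log^2n=O(g(n))$. Hence $\log\Delta(n)=O(g(n))$, and Proposition~\ref{prop: dehn and distortion} shows that $\delta(n)\leq e^{Kg(n)}$ for some constant $K$. In the other direction, Proposition~\ref{prop: realization} and Lemma~\ref{lem: lower bound} show that $e^{g(n)/K}\leq\Delta(Kn)$ for a sufficiently large integer $K$.

By (\ref{cond: growth}) there is an integer $\lambda$ with $g(\lambda n)\geq Kg(n)$ for all $n$. Thus $\delta(n)\leq e^{g(\lambda n)}$ and $e^{g(n)}\leq\Delta(K\lambda n)$. Since $\varphi_r=\mathrm{id}_V$, Proposition~\ref{prop: dehn and distortion} gives $\Delta\preceq\delta$, and so $\delta$ is equivalent to $e^{g(n)}$.
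\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: stretched}]
Groups in $\mathfrak{A}$ are coherent, because all subgroups of their vertex groups are finitely presented \cite{KS70,KS71}. The function $g(n)=n^\alpha$ satisfies (\ref{cond: growth}). It satisfies (\ref{cond: computable}) because the first $\lceil\log_2k\rceil$ binary digits of $\alpha$ determine $\alpha k$ up to a bounded error.

For the second assertion, let $\psi\colon[0,\infty)\to[0,\infty)$ be the continuous piecewise linear function with $\psi(0)=0$ whose slope alternates between $1/3$ and $2/3$ and changes exactly at the factorials. Then $g(n)=2^{\psi(\log_2n)}$ satisfies (\ref{cond: growth}) and (\ref{cond: computable}). A Dehn function $\delta$ equivalent to $e^{g(n)}$ has $\log\log\delta(n)=\log g(n)+O(1)$ for large $n$. Hence $\log\log\delta(n)/\log n$ has lower limit $1/3$ and upper limit $2/3$.
\end{proof}

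\begin{example}
The proof of the Main Theorem uses only the two inequalities of Proposition~\ref{prop: realization}, so it applies to the machine of Example~\ref{ex: successor} with $g(n)=\sqrt n$. The resulting group is the multiple HNN extension of $\Z^4$ with four stable letters, which act by
\begin{align*}
s_-&\colon(h,x,y,y')\mapsto(h,x,y+h,y'), & t&\colon(h,x,x,0)\mapsto2\cdot(h,x+h,0,x+h),\\
s_+&\colon(h,x,y,y')\mapsto(h,x,y,y'+h), & r&\colon(h,x,y,y')\mapsto(h,x,y,y').
\end{align*}
Its Dehn function is $e^{\sqrt n}$.
\end{example}

\end{document}
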